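\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\BN}[3]{\mathcal{M}^{#2}_{#1,#3}}
\newcommand{\Sc}{\mathcal{S}^r_{g,d}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{theoremintro}{Theorem}
\numberwithin{equation}{section}

\title{Components of Brill--Noether loci with more than $2g$ moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

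\begin{document}

\begin{abstract}
For fixed $r$ and large $g$, we classify the components of the Brill--Noether locus $\M^r_{g,d}$ that have dimension at least $(2+\varepsilon)g$ and meet an explicit open subset of $\M_g$. This subset contains every curve of large systole, and the general $k$-gonal curve once $k$ exceeds a constant. Such a component has the expected dimension, or is a gonality locus, or consists of curves on a rational normal surface scroll. The proof lifts obstructed curves to Legendrian curves in a flag variety. As applications, we decide exactly when $\M^1_{g,\lfloor d/r\rfloor}$ is a component of $\M^r_{g,d}$, we show that $\M^r_{g,d}$ is reducible for $2r+2\le d\le \frac{r}{r+2}g$, and for each $r\ge 4$ we find loci with $\rho>-g$ whose number of components grows at least linearly in $g$.
\end{abstract}

\maketitle

\section*{Introduction}

When the number $\rho=\rho(g,r,d)=g-(r+1)(g-d+r)$ is negative, the complex curves of genus $g$ carrying a $g^r_d$ form a proper closed subset $\BN{g}{r}{d}$ of $\M_g$. By a theorem of Steffen \cite{St}, each of its components has dimension at least $3g-3+\rho$. Equality was proved for $\rho=-1$ by Eisenbud and Harris \cite{EH}, and the next values of $\rho$ were treated by Edidin \cite{Ed}. Pflueger \cite{Pf} and Teixidor i Bigas \cite{Te} construct families of the expected dimension whenever $\rho\ge -g+3$, but their methods do not say what other components there are.

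Harris suggested that the naive count should be right down to dimension about $2g$, where hyperelliptic curves and covers of elliptic curves appear. His conjecture \cite{Ha82,Ha09} is that a component of the Hilbert scheme of smooth curves has the expected dimension if its image in $\M_g$ has codimension at most $g-4$. Ballico and Fontanari \cite{BF} found a counterexample of codimension about $g/2$, built from a pencil, and further examples on $k$-gonal curves are given in \cite[Appendix A]{Pf}. For $r=2$, Haburcak and Teixidor i Bigas \cite{HT} locate the transition. If $d>\frac{g+4}2$, the Severi variety gives the only component with a basepoint free $g^2_d$, while just below this bound a gonality locus forces a second component. What makes $r=2$ accessible is that the normal sheaf has rank one, so that it is non-special as soon as it has more than $g$ sections.

In this paper we find a substitute for that argument in every fixed rank $r$. It involves the invariant
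\[
\beta(C)=\max\left\{\frac{h^0(E)}{\rk E}\ :\ E \text{ semistable on } C,\ \rk E\le 2r,\ \mu(E)\le g-1\right\},
\]
which is upper semicontinuous on $\M_g$. Write $\Sc(k)$ for the closure in $\M_g$ of the set of normalizations of curves of degree $d$ on the balanced rational normal surface scroll in $\PP^r$ that meet the lines of the ruling $k$ times.

\begin{theoremintro}\label{thmA}
For every $r\ge 2$ there is a constant $c$ with the following property. Let $d\le g-1$ and $\rho<0$, and let $Z$ be a component of $\BN{g}{r}{d}$ such that $\dim Z>2g+c\,\beta(C)$ for some $C\in Z$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $\dim Z=3g-3+\rho$, and the general curve of $Z$ has a basepoint free $g^r_d$ giving a birational map $f$ with $H^1(N_f)=0$;
\item[(ii)] $Z=\BN{g}{1}{\lfloor d/r\rfloor}$;
\item[(iii)] $r\ge 4$ and $Z=\Sc(k)$ for some $k>d/r$.
\end{enumerate}
Given $\varepsilon>0$, there are $\sigma$ and $k_0$, depending only on $r$ and $\varepsilon$, such that for large $g$ the hypothesis holds whenever $\dim Z\ge(2+\varepsilon)g$ and $Z$ contains either $\BN{g}{1}{k_0}$ or a single curve of hyperbolic systole at least $\sigma$.
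\end{theoremintro}

The corresponding statement for Hilbert schemes is Theorem~\ref{thm:maps}: under the same hypothesis, a component is generically smooth of the expected dimension unless its curves lie on rational scrolls. These results reach codimension $(1-\varepsilon)g$, asymptotically the range proposed by Harris, but they do not settle the problem there. We do not know whether a component of dimension at least $(2+\varepsilon)g$ can consist entirely of curves with $\beta$ of the order of $g$. Nor do we prove that the component of type (i) is unique.

The next two theorems have no hypothesis on $\beta$. The first extends the threshold of \cite{HT} to all $r$.

\begin{theoremintro}\label{thmB}
Fix $r\ge2$ and let $g$ be large. Suppose $d\ge 2r$ and $\rho<0$, and put $\kappa=\lfloor d/r\rfloor$. Then $\BN{g}{1}{\kappa}$ is an irreducible component of $\BN{g}{r}{d}$ if and only if $\rho(g,1,\kappa)\ge\rho(g,r,d)$. In that case $\BN{g}{r}{d}$ is reducible as soon as $d\ge 2r+2$.
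\end{theoremintro}

The inequality holds for $d\le \frac{r}{r+2}g+r-1$ and fails for $d>\frac{r}{r+2}g+r$. For $r=2$ the last number is $\frac{g+4}{2}$. Above it only case (i) of Theorem~\ref{thmA} can occur (Corollary~\ref{cor:expected}).

Loci with at least three components are constructed in \cite{HT}. Case (iii) produces many more.

\begin{theoremintro}\label{thmC}
Fix $r\ge4$ and $\varepsilon>0$, and let $g$ be large. Suppose that $k>d/r>0$ and
\[
D(k):=g+2d-(r-3)k-7\ \ge\ \max\{(2+\varepsilon)g,\ 3g-3+\rho\}.
\]
Then $\Sc(k)$ is an irreducible component of $\BN{g}{r}{d}$ of dimension $D(k)$, and its general curve has gonality $k$. In particular, if $\frac{r}{r+3}<\alpha<\frac{r(r-2)}{r^2-3}$, the number of components of $\BN{g}{r}{\lfloor\alpha g\rfloor}$ is at least a positive constant times $g$.
\end{theoremintro}

The proof of Theorem~\ref{thmA} goes as follows. A non-zero element of $H^1(N_f)^\vee$ lifts $f$ to a Legendrian curve in the projectivized cotangent bundle of $\PP^r$. If $\beta$ is small, then after fixing a few points the deformations killed by the contact form are closed under Lie bracket. The leaves, which have codimension about $g$ at most, sweep out proper subvarieties of $\PP^r$. We show that these subvarieties have few deformations, and identify them by adjunction. The principle that curves with too many deformations accumulate on subvarieties with very negative canonical class comes from the geometric Manin conjecture, and the closest work we know is that of Lehmann, Riedl and Tanimoto \cite{LRT} on maps of large degree from a fixed curve. Here the curve varies and the degree is less than the genus.

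\section{Background}

We work over $\mathbb C$. The integer $r\ge2$ is fixed, and constants implied by $O(\cdot)$ depend only on $r$. A map from a curve is called birational if it is birational onto its image.

\subsection{Families of curves}

For a non-constant map $f\colon C\to P$ to a smooth projective variety, let $N_f$ be the cokernel of $T_C\to f^*T_P$ and let $\overline N_f$ be its quotient by torsion. Let $\mathcal B^r_{g,d}$ be the space of non-degenerate birational maps of degree $d$ from smooth curves of genus $g$ to $\PP^r$. It contains the Hilbert scheme of smooth non-degenerate curves as an open subset. Its components have dimension at least
\begin{equation}\label{eq:chi}
\chi(N_f)=4g-(r+1)(g-d)+r-3=3g-3+\rho+\dim \operatorname{PGL}_{r+1},
\end{equation}
and it is smooth of this dimension where $H^1(N_f)=0$.

\begin{defn}
A \emph{family of curves in $P$} consists of a connected complex manifold $B$, a smooth family $\cC\to B$ of curves of genus $g$, and a holomorphic map $\Phi\colon\cC\to P$, such that every $f_b\colon C_b\to P$ is birational and every characteristic map $T_bB\to H^0(\overline N_{f_b})$ is injective. A \emph{subfamily} is the restriction to a connected, locally closed submanifold of $B$.
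\end{defn}

An irreducible variety of pairwise non-isomorphic birational maps is a family in this sense on a dense open set. Indeed, along the integral curves of a vector field in the kernel of the characteristic map, the image curve would be constant. This observation and the following consequence are due to Arbarello and Cornalba (see \cite[Chapter XXI]{ACG}).

\begin{lemma}\label{lem:AC}
Let $B$ be a family of curves in a surface $S$, with $\dim B>g$. Then $H^1(N_{f_b})=0$ and $\dim B\le g-1-K_S\cdot C_b$.
\end{lemma}
\begin{proof}
The line bundle $\overline N_{f_b}$ has more than $g$ sections, so it is non-special. Its degree is at most $2g-2-K_S\cdot C_b$.
\end{proof}

Recall that $\BN{g}{1}{k}$ is irreducible of dimension $2g+2k-5$ for $2\le k\le \frac{g+2}2$, and that it lies in $\BN{g}{r}{d}$ when $rk\le d$. We also use the following consequence of a theorem of Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}.

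\begin{theorem}\label{thm:CGT}
The very general curve of an irreducible subvariety of $\M_g$ of dimension greater than $2g-2$ has simple Jacobian.
\end{theorem}

\subsection{Sections of semistable bundles}

Let $\beta_\infty(C)\ge\beta(C)\ge 1$ be the supremum defined like $\beta(C)$ but with no restriction on the rank. By the Harder--Narasimhan filtration and Serre duality, a bundle $E$ of rank at most $2r$ satisfies
\begin{equation}\label{eq:HN}
h^0(E)\le\beta(C)\rk E\ \text{ if }\mu_{\max}(E)\le g-1,\qquad h^1(E)\le\beta(C)\rk E\ \text{ if }\mu_{\min}(E)\ge g-1.
\end{equation}
The same holds in every rank with $\beta_\infty$. The sets $\{\beta\ge t\}\subset\M_g$ are constructible, since semistable bundles of given rank and degree are bounded. They are stable under specialization by Langton's theorem \cite{La}, so they are Zariski closed.

The next bound is the standard local estimate for a Bergman kernel, in the spirit of \cite{DW}.

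\begin{lemma}\label{lem:systole}
If $C$ has genus $g\ge2$ and systole $\sigma$, then $\beta_\infty(C)\le \dfrac{g-1}{2\log\cosh(\sigma/4)}$.
\end{lemma}
\begin{proof}
It suffices to treat a stable bundle $E$ of slope $w(g-1)$ with $w\le1$. By \cite{NS}, $E$ has a Hermitian metric whose curvature is a constant scalar multiple of the hyperbolic area form. On the unit disc, its sections become vector-valued holomorphic functions $u$ with pointwise square norm $|u|^2(1-|z|^2)^w$. Place a given point of $C$ at the origin. The disc $|z|<\tanh(\sigma/4)$ embeds in $C$, so the mean value inequality gives
\[
\|u\|^2_{L^2(C)}\ \ge\ |u(0)|^2\int_{|z|<\tanh(\sigma/4)}\frac{4\,dx\,dy}{1-|z|^2}\ =\ 8\pi\log\cosh(\sigma/4)\,|u(0)|^2 .
\]
Hence the square norms of an orthonormal basis of $H^0(E)$ add up to at most $\rk E/(8\pi\log\cosh(\sigma/4))$ at every point. Now integrate over $C$, which has area $4\pi(g-1)$.
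\end{proof}

\begin{lemma}\label{lem:cover}
If $\pi\colon C\to Y$ has degree $q$ and its ramification divisor has degree $b$, then
\[
\beta_\infty(C)\le q\,(\beta_\infty(Y)+1)+b/2 .
\]
\end{lemma}
\begin{proof}
Let $E$ be semistable of slope at most $g-1$, and let $G$ be the maximal destabilizing subbundle of $\pi_*E$. The bundle $\pi^*G$ is semistable and has a non-zero map to $E$, so $\mu(G)\le (g-1)/q=g(Y)-1+b/2q$. Twist $\pi_*E$ down by $\lceil b/2q\rceil$ points and apply \eqref{eq:HN}.
\end{proof}

Since surface groups are residually finite, every curve of genus at least $2$ has \'etale covers of arbitrarily large systole.

\begin{prop}\label{prop:gonal}
For every $\delta>0$ there is $k_0$ such that, for all large $g$, the locus $\BN{g}{1}{k_0}$ contains a curve with $\beta\le\delta g$.
\end{prop}
\begin{proof}
Take an \'etale cover $Y$ with large systole of a hyperelliptic curve of large genus. Let $h$ be the genus of $Y$ and $k_0$ the degree of the induced map $\phi\colon Y\to\PP^1$. By Lemma~\ref{lem:systole} we can arrange that $\beta_\infty(Y)+1+k_0\le\delta(h-1)$, and that this persists under small deformations. So we may assume that $\phi$ is simply branched, and that $0$ is a branch point and $\infty$ is not.

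Let $q$ be large and $0\le t<h-1+k_0$. Choose a polynomial $\psi$ of degree $q$ with $t$ double roots and $q-2t$ simple roots, whose non-zero critical values are not branch points of $\phi$. Let $C$ be the normalized fiber product of $\phi$ and $\psi$. It is connected, because $C\to Y$ is totally ramified over $\phi^{-1}(\infty)$, and it has a $g^1_{k_0}$. The map $C\to Y$ has ramification of degree $k_0(2q-2)-2t$, so
\[
g(C)-1=q(h-1+k_0)-k_0-t .
\]
Every large genus arises in this way, and Lemma~\ref{lem:cover} gives $\beta(C)\le \delta q(h-1)\le\delta g(C)$.
\end{proof}

Lemma~\ref{lem:systole} and Proposition~\ref{prop:gonal} prove the last sentence of Theorem~\ref{thmA}.

\section{Subvarieties swept out by a family of curves}

In this section and the next, $\beta\ge1$ is a real number and $s=\lfloor\beta\rfloor+1\ge 2$.

\begin{defn}
A family of curves in $\PP^r$ is \emph{admissible} if its members are non-degenerate of degree $d\le g-1$, they all satisfy $\beta(C_b)\le\beta$, and one of them has simple Jacobian.
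\end{defn}

The very general member of an admissible family has simple Jacobian, so its restriction to a connected open set is again admissible.

\begin{prop}\label{prop:sweep}
Let $B$ be an admissible family whose map to $\M_g$ has rank greater than $r^2s$ everywhere. Then there is an irreducible projective variety $X\subseteq\PP^r$, of dimension $n\ge 2$ at most the generic rank of $\Phi$, with the following property. For any birational morphism $\widetilde X\to X$ from a smooth projective variety, some member $C$ of $B$ lifts to $\widetilde X$, and:
\begin{enumerate}
\item[(a)] $A\cdot C\ge0$ for every effective divisor $A$ on $\widetilde X$;
\item[(b)] $h^0(\widetilde X,A)\le\beta$ for every divisor $A$ with $A\cdot C\le g-1$;
\item[(c)] $H^1(\cO_{\widetilde X})=0$;
\item[(d)] $\dim B\le -K_{\widetilde X}\cdot C+(3-n)g+O(\beta)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first fix points until the locus swept out stabilizes. Let $\cC^j$ be the $j$-th fiber power of $\cC$ over $B$, and let $\ev_j\colon\cC^j\to(\PP^r)^j$ be the evaluation map. Let $z=(b,x_1,\dots,x_j)$, with $f_b$ unramified at the $x_i$. The kernel of $d\ev_j$ at $z$ projects isomorphically onto
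\[
T(z)=\{u\in T_bB\ :\ u(x_1)=\dots=u(x_j)=0 \text{ in }\overline N_{f_b}\}.
\]
Let $t_j$ be the generic, hence minimal, dimension of $T(z)$, and put $n_j=t_j-t_{j+1}+1$. For general $z$, the space $T(z)$ generates a subsheaf of $\overline N_{f_b}$ of rank $n_j-1$. Thus $r\ge n_0\ge n_1\ge\dots\ge1$, and $n_0$ is the generic rank of $\Phi$. So there is $j\le(r-1)s$ with $n_j=n_{j+s}$; call this number $n$. As $t_j\ge\dim B-(r-1)j>0$, we have $n\ge2$.

Choose $z\in\cC^j$ very general. Near $z$, the fiber of $\ev_j$ is a manifold that embeds in $B$ as an admissible subfamily $B'$ of codimension at most $r^2s$. In particular its map to $\M_g$ is not constant. Let $\cC'$ be its total space. For $i\le s$, the evaluation map $\ev'_i$ on $(\cC')^i$ has generic rank $i+t_j-t_{j+i}=in$.

Let $X$ be the Zariski closure of $\Phi(\cC')$. We show that $\dim X=n$ by the usual count of sections (compare \cite{BM}). Choose an open set $U\subset\cC'$ that $\Phi$ maps submersively onto an $n$-dimensional manifold $G$. At a general point $(b,y,y')$ of $U\times_{B'}U$, the map $\ev_2'$ is a submersion to $G\times G$. Put $p=f_b(y)$. The curves that meet $U\cap\Phi^{-1}(p)$ then cover an open subset of $G$. A form of degree $t$ whose restriction to $G$ vanishes at $p$ to order greater than $td$ vanishes on all these curves, and so on $X$. Hence the Hilbert function of $X$ is at most $\binom{td+n}{n}$, and $\dim X=n$.

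The indeterminacy locus of the meromorphic lift $\cC'\dashrightarrow\widetilde X$ has codimension at least two. After removing a proper analytic subset of $B'$, we therefore have a family of curves in $\widetilde X$, and the image of $(\cC')^s\to\widetilde X^s$ contains an open set. Let $C$ be a general member. Then (a) is clear. Since $s$ general points of $\widetilde X$ impose $\min\{s,h^0(A)\}$ conditions on $H^0(A)$, some member satisfies $h^0(C_b,A)\ge\min\{s,h^0(A)\}$. As $s>\beta$, this gives (b).

Suppose that $H^1(\cO_{\widetilde X})\neq0$. The curves join general pairs of points, so the Albanese map does not contract them. The Jacobian of a very general member, being simple, is then isogenous to an abelian subvariety of $\operatorname{Alb}(\widetilde X)$. This leaves countably many possibilities for the curve, while $B'\to\M_g$ is not constant. This proves (c).

Finally, let $N$ be the normal sheaf of $C\to\widetilde X$ modulo torsion. The space $H^0(N)$ surjects onto the sum of the fibers of $N$ at $s$ general points. So every quotient bundle $Q$ of $N$ has $h^0(Q)\ge s\rk Q$. Taking for $Q$ the last Harder--Narasimhan quotient, we find $\mu_{\min}(N)>g-1$. By \eqref{eq:HN},
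\[
\dim B'\le h^0(N)\le\chi(N)+(n-1)\beta\le -K_{\widetilde X}\cdot C+(3-n)(g-1)+(n-1)\beta ,
\]
and (d) follows.
\end{proof}

We write $K=K_{\widetilde X}$, and $H$ for the pullback of the hyperplane class to $\widetilde X$.

\begin{lemma}\label{lem:adjoint}
In the situation of Proposition~\ref{prop:sweep}:
\begin{enumerate}
\item[(1)] If $h^0(K+(n-1)H)=0$, then $|H|$ maps $\widetilde X$ birationally onto a variety of minimal degree.
\item[(2)] There is a constant $c_1=c_1(r)$ such that, if $\dim B\ge g+c_1\beta$, then $\deg X\le2\beta$ and $h^0(K+(n+2)H)=O(\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde X=X_n\supset X_{n-1}\supset\dots\supset X_1=\Gamma$ be cut out by general members of $|H|$. These varieties are smooth and connected. By (c) and Kawamata--Viehweg vanishing, $H^1(\cO_{X_i})=0$ and $H^1(K_{X_i}+(i-2)H)=0$ for all $i\ge2$. Restricting one step at a time, we obtain
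\[
h^0(\Gamma,H)=h^0(\widetilde X,H)-n+1,\qquad g(\Gamma)\le h^0(K+(n-1)H).
\]
In case (1), $\Gamma$ is rational and $h^0(\widetilde X,H)=H^n+n$, as required.

For (2), put $P(t)=\chi(K+tH)$, which equals $h^0(K+tH)$ for $t\ge1$. By (d) and $d<g$,
\[
(K+(n-1)H)\cdot C\le 2g-\dim B+O(\beta)\le g-1
\]
if $c_1$ is large. By (b), the numbers $P(1),\dots,P(n-1)$ and $h^0(H)$ are at most $\beta$. Thus $g(\Gamma)\le\beta$, and Riemann--Roch on $\Gamma$ gives $H^n\le2\beta$. Now
\[
\sum_{i=0}^{n-1}(-1)^i\binom{n-1}{i}P(t-i)=\chi\big(\Gamma,K_\Gamma+(t-n+1)H\big)=g(\Gamma)-1+(t-n+1)H^n .
\]
Taking $t=n,\,n+1,\,n+2$ in turn shows that $P(n+2)=O(\beta)$.
\end{proof}

\section{Obstructed components of the space of maps}

We first show that the curves of an obstructed family move on proper subvarieties of $\PP^r$, at the cost of about $g$ parameters.

\begin{prop}\label{prop:contact}
Let $B$ be an admissible family with $H^1(N_{f_b})\neq0$ for all $b$. Then $B$ has an admissible subfamily $\Lambda$ of codimension at most $g+O(\beta)$ over which $\Phi$ has rank at most $r-1$.
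\end{prop}

\begin{proof}
Let $Y$ be the variety of lines in the cotangent spaces of $\PP^r$, with tautological bundle $\cL^{-1}$. It has dimension $2r-1$ and carries the contact form $\vartheta\colon T_Y\to\cL$. On the kernel of $\vartheta$, the form $d\vartheta$ is a well-defined symplectic form $\omega$ with values in $\cL$.

By Serre duality, $H^0(\overline N_{f_b}^\vee\otimes K_{C_b})\ne0$. After shrinking $B$, we choose non-zero elements of these spaces depending holomorphically on $b$. After shrinking again, they define a holomorphic lift $h\colon\cC\to Y$ of $\Phi$. By construction $h_b$ is tangent to $\ker\vartheta$, and $K_{C_b}\otimes h_b^*\cL^{-1}$ has a non-zero section. Thus
\[
\deg h_b^*\cL\le 2g-2,\qquad h^0(h_b^*\cL)\le g .
\]
The form $\theta=h^*\vartheta$ vanishes on the fibers of $\cC\to B$. So it defines linear maps
\[
\alpha\colon T_bB\longrightarrow H^0(h_b^*\cL),\qquad \alpha(u)=\theta(\tilde u),
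\]
where $\tilde u$ is any local lift of $u$ to $\cC$.

Let $T\subset h_b^*\ker\vartheta$ be the line subbundle spanned by the tangent directions of $C_b$, and let $E=T^\perp/T\subset\overline N_{h_b}$. This bundle has rank $2r-4$, and $\omega$ descends to it. If $\alpha(u)=0$, then $u$ is a section of $E$. To see this, take local coordinates $(b,x)$ on $\cC$ and trivialize $\cL$. Then $\theta=\sum a_i\,db_i$, so $d\theta(\partial_x,u)=\partial_x\alpha(u)=0$.

Let $E^+\subseteq E$ be the part of the Harder--Narasimhan filtration with slopes greater than $g-1$. All slopes of $(E^+)^\vee\otimes h_b^*\cL$ are less than $g-1$, so $\omega$ vanishes on $E^+$. By \eqref{eq:HN}, $h^0(E/E^+)<j:=2rs$. Hence a section of $E$ that vanishes at $j$ general points lies in $E^+$. For $z=(b,x_1,\dots,x_j)\in\cC^j$ with $h_b$ unramified at the $x_i$, put
\[
\cD(z)=\{u\in T_bB\ :\ \alpha(u)=0,\ \ u(x_1)=\dots=u(x_j)=0\text{ in }\overline N_{h_b}\}.
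\]
We have shown that, for every $b$ and general $x_i$,
\begin{equation}\label{eq:isotropic}
d\theta(\tilde u,\tilde v)=0\ \text{ along } C_b\quad\text{for all }u,v\in\cD(z).
\end{equation}
By continuity, \eqref{eq:isotropic} holds on the whole dense open set where $\dim\cD(z)$ is minimal.

Let $B'$ be the germ of the fiber of $\cC^j\to Y^j$ at a very general point $z$. As in the proof of Proposition~\ref{prop:sweep}, it is a subfamily of $B$, of codimension at most $(2r-2)j$. The spaces $\cD(z')$ form the subbundle $\ker\alpha$ of $T_{B'}$, which has corank at most $g$. If $u,v$ are vector fields in this subbundle, then $\theta(\tilde u)$ and $\theta(\tilde v)$ vanish identically, and \eqref{eq:isotropic} gives
\[
\alpha([u,v])=\theta([\tilde u,\tilde v])=-d\theta(\tilde u,\tilde v)=0 .
\]
By the Frobenius theorem, the subbundle is integrable. Let $\Lambda$ be its local leaf through $z$. Over $\Lambda$ we have $\theta=0$. This says that at each point the image of $d\Phi$ is annihilated by the cotangent line given by $h$.
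\end{proof}

We now recover the lost parameters.

\begin{theorem}\label{thm:maps}
There is a constant $c=c(r)$ with the following property. Let $d\le g-1$, let $B$ be a component of $\mathcal B^r_{g,d}$, and let $Z$ be the closure of its image in $\M_g$. Suppose that $\dim Z>2g+c\beta$, where $\beta=\beta(C)$ for some $C\in Z$. Then one of the following holds for the general $f\in B$.
\begin{enumerate}
\item[(1)] $H^1(N_f)=0$, so that $B$ is generically smooth of the expected dimension.
\item[(2)] The map $f$ factors through a bundle $\PP(\cE)\to\PP^1$ that is mapped birationally onto a scroll in $\PP^r$ by a subsystem of $|\cO(1)|$. Here $\cE$ is globally generated of rank $n$ and degree $\nu$, with $2\le n\le r-2$ and $\nu\ge r-n+1$. If the curve has degree $k$ over $\PP^1$, then
\begin{equation}\label{eq:scroll}
\dim B\le 3g-n(g-d)-(\nu-2)k+O(\beta).
\end{equation}
\end{enumerate}
The implied constant does not change when $c$ is increased.
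\end{theorem}

\begin{proof}
Suppose that (1) fails. By semicontinuity and Theorem~\ref{thm:CGT}, we may replace $B$ by a dense open subset of its reduction on which it is an admissible family and the map to $\M_g$ has constant rank $\dim Z$. A subfamily of codimension $t$ then has rank at least $\dim Z-t$ over $\M_g$.

Apply Proposition~\ref{prop:contact} to an arbitrary small open subset of $B$. For large $c$, the subfamily $\Lambda$ satisfies the hypotheses of Proposition~\ref{prop:sweep} and Lemma~\ref{lem:adjoint}(2). So, for a Zariski dense set of points $b\in B$, the curve $f_b(C_b)$ lies on a variety $X_b$ of dimension $n\le r-1$ with
\[
\deg X_b\le2\beta,\qquad h^0(K+(n+2)H)=O(\beta).
\]
These varieties lie in finitely many Chow varieties. Let $J$ be a component of the Zariski closure of the set of pairs $(b,X_b)$ that dominates $B$, and let $\mathcal X$ be the closure of its image in the Chow variety. The $X_b$ are dense in $\mathcal X$.

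We claim that $\dim\mathcal X=O(\beta)$. Over a dense open subset of $\mathcal X$ there is a simultaneous resolution. Just as for curves, the tangent space to $\mathcal X$ at a general point injects into $H^0(\mathcal N)$, where $\mathcal N$ is the normal sheaf of $\widetilde X\to\PP^r$ modulo torsion. Exterior product with $\bigwedge^nT_{\widetilde X}$ embeds $\mathcal N$ in $K\otimes\bigwedge^{n+1}T_{\PP^r}$. Since $\Omega^{n+1}_{\PP^r}(n+2)$ is globally generated, this bundle embeds in a sum of $O(1)$ copies of $\cO(K+(n+2)H)$. The claim follows.

The fiber of $J\to\mathcal X$ through a very general point now gives an admissible subfamily of $B$ of codimension $O(\beta)$ whose curves lie in one proper subvariety of $\PP^r$. Apply Proposition~\ref{prop:sweep} to this subfamily. We obtain a non-degenerate variety $X$, of some dimension $n$ with $2\le n\le r-1$, such that
\[
\dim B\le-K\cdot C+(3-n)g+O(\beta).
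\]
In particular $r\ge3$. Put $a=g-d>0$ and $x=\dim B-2g$. By hypothesis and by \eqref{eq:chi},
\begin{equation}\label{eq:x}
x>c\beta,\qquad x\ge 2g-(r+1)a .
\end{equation}
If $K+(n-1)H$ were effective, Proposition~\ref{prop:sweep}(a) would give $-K\cdot C\le(n-1)d$ and so $x\le O(\beta)$, which is false for large $c$. By Lemma~\ref{lem:adjoint}(1), $X$ is a birational projection of a variety of minimal degree $\nu=\deg X\ge r-n+1\ge 2$. By the classification of del Pezzo and Bertini \cite{EHmin}, there are three cases.

If it is a quadric, then $n=r-1$ and $K+nH$ is effective. So
\begin{equation}\label{eq:quadric}
x\le g-(r-1)a+O(\beta)\le\tfrac12x+O(\beta)
\end{equation}
by \eqref{eq:x}, a contradiction for large $c$.

If it is a cone over the Veronese surface, then $r\le n+3$. We may take for $\widetilde X$ the bundle $\PP(\cO(2)\oplus\cO^{n-2})$ over $\PP^2$, on which $2K+(2n-1)H$ is effective. As $4n-2\ge r+1$, we get $x\le\frac12g-(n-\frac12)a+O(\beta)\le\frac14x+O(\beta)$, again a contradiction.

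So it is a rational normal scroll. We may take $\widetilde X=\PP(\cE)$, where $-K=nH-(\nu-2)F$ and $F$ is a fiber. This gives \eqref{eq:scroll}. The case $n=r-1$ would lead to \eqref{eq:quadric}, so $n\le r-2$. Finally $\nu\le h^0(H)\le\beta$ and $k\le d$, so there are finitely many possibilities for $(\cE,k)$. Each is a constructible condition on $f$, and the argument applies to any dense open subset of $B$. Hence one of them holds for the general $f$.
\end{proof}

\section{The large components of Brill--Noether loci}

For $r\ge3$, let $S\subset\PP^r$ be the balanced scroll of degree $r-1$. It is the Hirzebruch surface $\mathbb F_m$, where $m\in\{0,1\}$ and $m\equiv r-1 \pmod 2$. Let $F$ be a fiber and $\Sigma$ a section with $\Sigma^2=m$. Then
\[
H=\Sigma+\tfrac{r-1-m}{2}F,\qquad -K_S=2H-(r-3)F .
\]
The class with $H\cdot\gamma=d$ and $F\cdot\gamma=k$ is
\[
\gamma=k\Sigma+lF,\qquad l=d-\tfrac{r-1+m}{2}\,k,\qquad e:=-K_S\cdot\gamma=2d-(r-3)k .
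\]
Let $V$ be the space of birational maps to $S$ of genus $g$ and class $\gamma$, so that $\Sc(k)$ is the closure of its image in $\M_g$. Suppose that $e\ge4$ and $V\neq\emptyset$. Then $V$ has pure dimension $g-1+e$ and maps with nodal image are dense in it (see \cite{Ha86,Ty}), and by Tyomkin's theorem \cite{Ty} it is irreducible. As $\dim\operatorname{Aut}S=6$, the locus $\Sc(k)$ is irreducible and
\begin{equation}\label{eq:upper}
\dim\Sc(k)\le g+e-7=D(k).
\end{equation}

\begin{lemma}\label{lem:comb}
Let $S'=\PP(\cE)$, where $\cE$ is globally generated of rank $2$ and degree $r-1$ on $\PP^1$. Let $f\colon C\to S'$ be a non-constant map with $H^1(N_f)=0$. At general points of $C$, attach fibers and, if $S'=S$, general curves of $|\Sigma|$. If the image cycle of the resulting stable map has a component of multiplicity one, and has degrees $d$ and $k$ against $H$ and $F$, then $C\in\Sc(k)$.
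\end{lemma}

\begin{proof}
The restriction of $T_{S'}$ to each attached curve is globally generated. So $H^1$ of the pullback of $T_{S'}$ to the nodal curve equals $H^1(C,f^*T_{S'})$, and $H^1(T_C)$ surjects onto this group. All obstructions can therefore be removed by varying $C$. Hence the stable map deforms while its nodes are smoothed and $\cE$ is deformed to the balanced bundle. The general deformation is birational, since otherwise its image cycle, and so the limit cycle, would be divisible by an integer greater than one. The stable model of the special fiber is $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that (ii) fails. Then the general curve of $Z$ has gonality greater than $d/r$. Take a $g^r_d$ on a very general curve of $Z$ and remove its basepoints. If the resulting map were not birational, its image would be rational by Theorem~\ref{thm:CGT} and of degree at least $r$, giving a pencil of degree at most $d/r$. So $Z$ is dominated by a component $B$ of $\mathcal B^r_{g,d'}$ for some $d'\le d$. We apply Theorem~\ref{thm:maps} to $B$.

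In case (1), $\dim Z\le3g-3+\rho(g,r,d')$. Steffen's bound forces $d'=d$ and equality, which is (i).

In case (2) we have $r\ge4$ and $k>d/r$. Put $a=g-d'$ and $x=\dim B-2g$. By \eqref{eq:scroll},
\[
x\le g-na-\frac{(r-n-1)(g-a)}{r}+O(\beta).
\]
The main term on the right is an affine function of $n$. Its values at $n=3$ and $n=r-1$ are $\frac2r(2g-(r+2)a)$ and $g-(r-1)a$, and both are at most $x/2$ by \eqref{eq:x}. For large $c$ it follows that $n=2$.

Thus $Z$ is dominated by a family of curves in a ruled surface $\PP(\cE)$ with $\deg\cE=\nu\ge r-1$. Elementary transformations at $\nu-r+1$ general points reduce us to $\nu=r-1$. They do not change $d'$ or $k$, because the general member of the family avoids these points. The family has dimension greater than $g$, so $H^1(N_f)=0$ by Lemma~\ref{lem:AC}. Attaching $d-d'$ fibers and using Lemma~\ref{lem:comb}, we get $Z\subseteq\Sc(k)\subseteq\BN{g}{r}{d}$. Lemma~\ref{lem:AC} also gives $e>g$, so $\Sc(k)$ is irreducible, and (iii) holds.
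\end{proof}

\begin{cor}\label{cor:expected}
There is $\delta=\delta(r)>0$ such that, if $g$ is large, $\rho<0$ and $d>\frac{r}{r+2}g+r$, then every component of $\BN{g}{r}{d}$ that contains a curve with $\beta\le\delta g$ has the expected dimension.
\end{cor}

\begin{proof}
Every component has dimension at least $3g-3+\rho\ge2g+\frac{2}{r+2}g-O(1)$, so Theorem~\ref{thmA} applies if $\delta$ is small. In this range $\BN{g}{1}{\lfloor d/r\rfloor}$ has dimension less than $3g-3+\rho$. So does $\Sc(k)$ for $r\ge4$ and $k>d/r$. Indeed, $D(k)\ge3g-3+\rho$ would imply $d\le\frac{r(r-2)}{r^2-3}g+O(1)$, and $\frac{r-2}{r^2-3}<\frac1{r+2}$.
\end{proof}

\section{Reducible Brill--Noether loci}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The inequality is necessary by Steffen's bound. Assume that it holds, so that $d\le\frac r{r+2}g+r$. Let $Z$ be a component of $\BN{g}{r}{d}$ containing $\BN{g}{1}{\kappa}$. Then $\dim Z\ge2g+2\kappa-5\ge2g-1$.

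Suppose first that $3d<g$. By projection to $\PP^2$ and Lemma~\ref{lem:AC}, curves with a birational $g^r_d$ have at most $g-1+3d<2g-1$ moduli. So the very general curve of $Z$ has a $g^r_d$ that is not birational. By Theorem~\ref{thm:CGT} it has a pencil of degree at most $d/r$, and $Z=\BN{g}{1}{\kappa}$.

Suppose now that $3d\ge g$. For large $g$ we have $\dim Z\ge(2+\frac1{2r})g$ and $\kappa\ge k_0$, so Theorem~\ref{thmA} applies. In case (i), $\dim Z\le\dim\BN{g}{1}{\kappa}$ and the two loci coincide. In case (iii), \eqref{eq:upper} would give
\[
2g+\tfrac{2}{r}d-7\le\dim Z<g+d+\tfrac{3}{r}d-7,
\]
that is, $d>\frac r{r+1}g$, which is false for large $g$. So $Z=\BN{g}{1}{\kappa}$ in all cases.

It remains to find a curve of $\BN{g}{r}{d}$ of gonality greater than $\kappa$ when $d\ge2r+2$. If $(r,d)=(2,8)$, take a double cover of a smooth plane quartic, which has gonality $6$ by the Castelnuovo--Severi inequality. Otherwise $k=\lfloor d/(r+1)\rfloor\ge2$ satisfies $2k>\kappa$, because $2kr\le d\le(r+1)k+r$ forces $(r,d)=(2,8)$. Fix an elliptic curve $Y$. Its simply branched covers of degree $k$ with full symmetric monodromy have $2g-3$ moduli, and they lie in $\BN{g}{r}{d}$ because $Y$ has a $g^r_{r+1}$. A pencil of degree at most $\kappa$ on such a cover does not factor through $Y$. As the cover has no intermediate curves, the pencil gives a birational map to $Y\times\PP^1$ of anticanonical degree at most $2\kappa$. If all these covers had such a pencil, Lemma~\ref{lem:AC} would give $2g-3\le g-1+2\kappa$. This contradicts $\kappa\le g/4+1$.
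\end{proof}

\section{Brill--Noether loci with many components}

Throughout this section $r,\varepsilon,g,d,k$ are as in Theorem~\ref{thmC}, and $\gamma,l,e,V$ are as in Section 4. The hypothesis on $D(k)$ gives
\[
(r-3)k\le2d-g,\qquad (r-3)k\le(r-2)g-(r-1)d+O(1).
\]
Eliminating $d$, and then using $k>d/r$, we obtain
\begin{equation}\label{eq:ranges}
\frac{g}{r+3}<k\le\frac g{r+1}+O(1),\qquad \frac{r}{r+3}\,g<d\le\frac{r(r-2)}{r^2-3}\,g+O(1).
\end{equation}
So $d\le g-1$, $\rho<0$ and $e>g$ for large $g$. Moreover, $k$ and $l\ge d-rk/2$ are both bounded below by a positive constant times $g$.

\begin{lemma}\label{lem:small}
Given $\delta>0$, for large $g$ the locus $\Sc(k)$ contains a curve with $\beta\le\delta g$.
\end{lemma}

\begin{proof}
Fix a smooth curve $Y_0\in|tH|$ on $S$ with $t$ large, and an \'etale cover $Y\to Y_0$ of genus $h$ with $\beta_\infty(Y)+1\le\delta(h-1)/2$. Put $q=\lfloor(g-1)/(h-1)\rfloor$. Let $C\to Y$ be a connected cover of degree $q$ with $b=2(g-1)-2q(h-1)<2h$ simple branch points. Then $C$ has genus $g$, and $\beta(C)\le\delta g$ for large $g$ by Lemma~\ref{lem:cover}.

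Let $f\colon C\to S$ be the composite. The line bundle $\overline N_f$ is the pullback of the normal bundle of $Y_0$. Its degree is $2g-2-b-K_S\cdot f_*C$, which exceeds $2g-2$ for large $g$, so $H^1(N_f)=0$. The coefficients of $\Sigma$ and $F$ in $f_*C$ are $O(g/t)$, so they are less than $k$ and $l$ if $t$ was chosen large enough. Attach the missing sections and fibers, and apply Lemma~\ref{lem:comb}.
\end{proof}

\begin{lemma}\label{lem:dim}
The locus $\Sc(k)$ has dimension $D(k)$.
\end{lemma}

\begin{proof}
The tangent space to a fiber of $V\to\M_g$ is $H^0(f^*T_S)$. By semicontinuity, it is enough to find a stable map in the closure of $V$ with $h^0(f^*T_S)\le6$.

Fix a smooth curve $Y_0\in|tH|$, with $t\ge3$ so large that $H^0(T_S)\to H^0(T_S|_{Y_0})$ is surjective. Add general fibers and general sections in $|\Sigma|$ to obtain a nodal curve of class $\gamma$. Group as many of the added curves as possible into disjoint pairs, each consisting of a section and a fiber. For each pair, mark the node where the two curves meet, and two nodes of each with $Y_0$. For each unpaired curve, mark three nodes with $Y_0$. Normalizing the unmarked nodes gives a connected curve of arithmetic genus at most $g(Y_0)+\max\{2l+k,\,3k\}$. This is less than $g$ for large $g$, since by \eqref{eq:ranges}
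\[
2l+k\le2d-(r-2)k<\frac{r+2}{r}\,d\le\frac{r^2-4}{r^2-3}\,g+O(1),\qquad 3k\le\frac35g+O(1).
\]
On the other hand, the class $\gamma$ has arithmetic genus at least $(k-1)(l-1)\ge g$. So we can mark further nodes until the partial normalization $f\colon C_0\to S$ has arithmetic genus $g$. On each component $R$ we have $H^1(N_{R/S})=H^1(K_R-K_S|_R)=0$. Hence all the nodes can be smoothed, and $f$ lies in the closure of $V$.

Take a section of $f^*T_S$. After subtracting a vector field on $S$, we may assume that it vanishes on $Y_0$. Consider the sequence
\[
0\to\cO(2\Sigma-mF)\to T_S\to\cO(2F)\to0 .
\]
The quotient has degree $0$ on the fibers, so the image of our section vanishes on them. This image then has three zeros on each added section, where the degree is $2$, so it vanishes identically. Our section therefore lies in the subbundle. This has degree $m\le1$ on the added sections, where there are two zeros, and degree $2$ on the fibers, where there are then three. So the section is zero, and $h^0(f^*T_S)\le h^0(T_S)=6$.
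\end{proof}

\begin{lemma}\label{lem:gon}
The general curve of $\Sc(k)$ has gonality $k$.
\end{lemma}

\begin{proof}
Let $C$ be very general, and let $\pi$ be the pencil of degree $k$ given by the ruling. Suppose that $C$ has a pencil $p$ of smaller degree. If $(\pi,p)\colon C\to\PP^1\times\PP^1$ is birational, Lemma~\ref{lem:AC} gives $D(k)\le g-1+4k<2g$, a contradiction. Otherwise its image is rational by Theorem~\ref{thm:CGT}, and $\pi=\psi\circ\pi'$ with $\psi\colon\PP^1\to\PP^1$ and $\deg\pi'=k'\le k/2$. Then $C$ maps birationally to the Hirzebruch surface $\psi^*S$, with anticanonical degree $e-2k+2k'\le e-k$. Lemma~\ref{lem:AC} gives $g+e-7\le g-1+e-k$, which is false for large $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $Z$ be a component of $\BN{g}{r}{d}$ containing $\Sc(k)$. By Lemma~\ref{lem:dim} and Lemma~\ref{lem:small} with $\delta<\varepsilon/c$, Theorem~\ref{thmA} applies to $Z$. Case (ii) is excluded by Lemma~\ref{lem:gon}. In case (i), $\dim Z\le D(k)$ by hypothesis. In case (iii), $Z=\Sc(k^*)$ with $k^*\ge k$ by Lemma~\ref{lem:gon}, so $\dim Z\le D(k^*)\le D(k)$ by \eqref{eq:upper}. In both cases $Z=\Sc(k)$.

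For the last assertion, let $d=\lfloor\alpha g\rfloor$. The two conditions on $\alpha$ say that $D(d/r)$ exceeds both $2g$ and $3g-3+\rho$ by a positive multiple of $g$. So, for small $\varepsilon$, the hypothesis holds for all $k$ in an interval whose length is proportional to $g$. Distinct values of $k$ give components of distinct dimensions.
\end{proof}

\begin{example}
For $r\ge4$ we have $\frac{r-1}{r+1}<\frac{r(r-2)}{r^2-3}$. Taking $\alpha$ between these two numbers gives loci with $\rho\ge-g+3$, the range of \cite{Pf,Te}. For instance, let $r=4$, $g=1000t$ and $d=612t$, with $t$ large. The expected dimension is $2060t-23$. The locus $\BN{g}{1}{153t}$ is a component of dimension $2306t-5$. For each $k$ with $153t<k\le164t+16$, the nodal curves on a cubic scroll in $\PP^4$ give a further component, of dimension $2224t-k-7$. So $\BN{g}{4}{d}$ has at least $11t+17$ components.
\end{example}

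\begin{thebibliography}{99}

\bibitem{ACG}
Arbarello, E., Cornalba, M., Griffiths, P.:
Geometry of algebraic curves, Volume II.
Grundlehren Math. Wiss. 268, Springer, 2011.

\bibitem{BF}
Ballico, E., Fontanari, C.:
A few remarks about the Hilbert scheme of smooth projective curves.
Comm. Algebra, \textbf{42}(9), 3895--3901, 2014.

\bibitem{BM}
Bogomolov, F., McQuillan, M.:
Rational curves on foliated varieties.
In: Foliation theory in algebraic geometry, 21--51. Springer, 2016.

\bibitem{CGT}
Ciliberto, C., van der Geer, G., Teixidor i Bigas, M.:
On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms.
J. Algebraic Geom., \textbf{1}, 215--229, 1992.

\bibitem{DW}
DeGeorge, D., Wallach, N.:
Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$.
Ann. of Math. (2), \textbf{107}, 133--150, 1978.

\bibitem{Ed}
Edidin, D.:
Brill--Noether theory in codimension-two.
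J. Algebraic Geom., \textbf{2}(1), 25--67, 1993.

\bibitem{EHmin}
Eisenbud, D., Harris, J.:
On varieties of minimal degree (a centennial account).
In: Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Part 1, 3--13. Amer. Math. Soc., 1987.

\bibitem{EH}
Eisenbud, D., Harris, J.:
Irreducibility of some families of linear series with Brill--Noether number $-1$.
Ann. Sci. \'Ecole Norm. Sup. (4), \textbf{22}(1), 33--53, 1989.

\bibitem{HT}
Haburcak, R., Teixidor i Bigas, M.:
Some reducible and irreducible Brill--Noether loci.
arXiv:2503.16255, 2025.

\bibitem{Ha82}
Harris, J.:
Curves in projective space. With the collaboration of D. Eisenbud.
Presses de l'Universit\'e de Montr\'eal, 1982.

\bibitem{Ha86}
Harris, J.:
On the Severi problem.
Invent. Math., \textbf{84}(3), 445--461, 1986.

\bibitem{Ha09}
Harris, J.:
Brill--Noether theory.
In: Surveys in Differential Geometry XIV, 131--143. International Press, 2009.

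\bibitem{La}
Langton, S.:
Valuative criteria for families of vector bundles on algebraic varieties.
Ann. of Math. (2), \textbf{101}, 88--110, 1975.

\bibitem{LRT}
Lehmann, B., Riedl, E., Tanimoto, S.:
Non-free curves on Fano varieties.
arXiv:2304.05438, 2023.

\bibitem{NS}
Narasimhan, M. S., Seshadri, C. S.:
Stable and unitary vector bundles on a compact Riemann surface.
Ann. of Math. (2), \textbf{82}, 540--567, 1965.

\bibitem{Pf}
Pflueger, N.:
Linear series with $\rho<0$ via thrifty Lego building.
J. Reine Angew. Math., \textbf{797}, 193--228, 2023.

\bibitem{St}
Steffen, F.:
A generalized principal ideal theorem with an application to Brill--Noether theory.
Invent. Math., \textbf{132}, 73--89, 1998.

\bibitem{Te}
Teixidor i Bigas, M.:
Brill--Noether loci.
Manuscripta Math., \textbf{176}(1), Paper No. 14, 2025.

\bibitem{Ty}
Tyomkin, I.:
On Severi varieties on Hirzebruch surfaces.
Int. Math. Res. Not. IMRN, 2007. arXiv:math/0607807.

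\end{thebibliography}

\end{document}
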